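\documentclass{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf 1}
\newcommand{\Sing}{\mathbf S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dt}{\,\mathrm dt}
\newcommand{\dv}{\,\mathrm dv}
\newcommand{\dw}{\,\mathrm dw}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\supp}{supp}

\title{\bfseries Boundedness and regularity of all $H$-solutions of the space-homogeneous Landau equation with very soft potentials}
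\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the space-homogeneous Landau equation with exponent $\gamma\in[-3,-2)$, where $\gamma=-3$ is the Coulomb case. We prove that every $H$-solution with finite mass, energy and entropy is a classical solution for positive times, and is bounded on the whole velocity space. Thus the singular set, known to have zero parabolic Hausdorff measure of dimension $\frac72|2+\gamma|$ for the solutions produced by Villani's scheme, is empty for all $H$-solutions. No higher moment, symmetry or approximation procedure is assumed. As a consequence, a bounded initial datum with finite mass and energy launches exactly one $H$-solution. The proof rests on a local entropy identity, which we derive from the finiteness of the entropy dissipation.
\end{abstract}

\tableofcontents

\section{Introduction}

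\subsection{The problem and the main results}

The subject of this paper is the Landau equation
\begin{equation}\label{e:landau}
\partial_tf(t,v)=\nabla_v\cdot\int_{\R^3}a(v-w)\big(f(t,w)\nabla_vf(t,v)-f(t,v)\nabla_wf(t,w)\big)\dw ,\qquad (t,v)\in(0,T)\times\R^3,
\end{equation}
with
\[
a(z):=|z|^{\gamma+2}\Pi(z),\qquad \Pi(z):=\mathrm{Id}-\frac{z\otimes z}{|z|^2},\qquad \gamma\in[-3,-2).
\]
The initial datum $f_{\rm in}\ge0$ is only required to satisfy
\begin{equation}\label{e:ini}
0<m_0\le\int f_{\rm in}\dv\le M_0,\qquad \int |v|^2f_{\rm in}\dv\le E_0,\qquad \int f_{\rm in}|\ln f_{\rm in}|\dv\le H_0 .
\end{equation}
In double integrals we write $z=v-w$, $g=g(v)$ and $g_*=g(w)$. The following notion is due to Villani \cite{V98}, who proved that a global solution of this kind exists for every such datum.

\begin{defn}\label{d:H}
Let $0<T\le\infty$. A function $f\ge0$, continuous from $[0,T)$ to $\mathcal D'(\R^3)$ with $f(0)=f_{\rm in}$, is an \emph{$H$-solution} if the following conditions hold.
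\begin{enumerate}
\item For a.e. $t$, $f(t)$ has the mass, momentum and energy of $f_{\rm in}$, and $\int f\ln f(t)\le\int f_{\rm in}\ln f_{\rm in}$.
\item The distribution $\mathbf F:=2\Pi(z)(\nabla_v-\nabla_w)\sqrt{|z|^{\gamma+2}ff_*}$ is square integrable: for some $D_0<\infty$,
\[
\int_0^TD(t)\dt\le D_0,\qquad\text{where }D(t):=\tfrac12\iint|\mathbf F|^2\dv\dw .
\]
\item For all $\varphi\in C_c^\infty((0,T)\times\R^3)$,
\[
\iint f\,\partial_t\varphi\dv\dt=\tfrac12\iiint\sqrt{|z|^{\gamma+2}ff_*}\;\mathbf F\cdot\big(\nabla\varphi-(\nabla\varphi)_*\big)\dv\dw\dt .
\]
\end{enumerate}
\end{defn}

The inequality $\int f\ln f(t)+\int_0^tD\le\int f_{\rm in}\ln f_{\rm in}$ is often made part of the definition. We do not need it. When it holds, $D_0$ is controlled by the constants in \eqref{e:ini}.

\begin{defn}
The \emph{singular set} $\Sing[f]$ consists of the points of $(0,T)\times\R^3$ having no neighborhood on which $f$ is essentially bounded.
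\end{defn}

Golse, Imbert, Ji and Vasseur \cite{GIJV} consider the $H$-solutions obtained from Villani's approximation scheme. They prove that the singular set has zero parabolic Hausdorff measure of dimension $\frac72|2+\gamma|$, and that it lies on the axis when the solution is axisymmetric. (They use backward cylinders, so their singular set is contained in ours.) Our main result removes both the singular set and the restriction on the solution.

\bigskip
\noindent\textbf{Theorem A.}
{\it Let $\gamma\in[-3,-2)$ and let $f$ be any $H$-solution of \eqref{e:landau} whose initial datum satisfies \eqref{e:ini}. Then $\Sing[f]=\varnothing$. More precisely, for each $\tau\in(0,T)$,
\begin{equation}\label{e:main}
\|f\|_{L^\infty((\tau,T)\times\R^3)}\le C(\tau,\gamma,m_0,M_0,E_0,H_0,D_0).
\end{equation}
Moreover $f$ is a classical solution: $\partial_v^\beta f$ and $\partial_t\partial_v^\beta f$ are continuous on $(0,T)\times\R^3$ for every multi-index $\beta$.}

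\bigskip
In \cite{GIJV}, the approximation scheme serves to produce a local inequality for truncated entropies. Our second result shows that the corresponding \emph{identity} follows from Definition~\ref{d:H}. For $\kappa>0$, put
\[
h^\kappa(s):=s\ln_+(s/\kappa)-(s-\kappa)_+,\qquad L^\kappa:=\ln_+(f/\kappa),\qquad X:=\frac{\nabla f}f,\qquad Y^\kappa:=\nabla L^\kappa=\un_{f>\kappa}X,
\]
with $X=0$ where $f=0$. These gradients are functions, by \eqref{e:desv} below. For vector fields $V,W$, put
\[
\cD(V,W):=\iint ff_*\,a(z)(V-V_*)\cdot(W-W_*)\dv\dw,\qquad\cD(V):=\cD(V,V).
\]

\smallskip
\noindent\textbf{Theorem B.}
{\it Let $f$ be as in Theorem A. For all $\kappa>0$ and $\varphi\in C_c^\infty((0,T)\times\R^3)$,
\begin{equation}\label{e:chain}
\iint h^\kappa(f)\,\partial_t\varphi\dv\dt=\tfrac12\int_0^T\cD\big(X,\varphi Y^\kappa+L^\kappa\nabla\varphi\big)\dt ,
\end{equation}
and the integral on the right converges absolutely in $(t,v,w)$.}

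\bigskip
Theorem B is proved first, when $f$ is not yet known to be regular. Theorem A then settles uniqueness for bounded data.

\bigskip
\noindent\textbf{Corollary C.}
{\it Let $\gamma\in[-3,-2)$. Two $H$-solutions that coincide at a positive time coincide at all later times. If $f_{\rm in}\in L^\infty(\R^3)$ satisfies \eqref{e:ini}, there is exactly one $H$-solution with datum $f_{\rm in}$, and it belongs to $L^\infty((0,T)\times\R^3)$.}

\bigskip
We do not track the dependence on $\tau$ in \eqref{e:main}, nor do we discuss higher time derivatives. For general data \eqref{e:ini}, a loss of uniqueness at $t=0$ is not excluded.

\subsection{Earlier results and related works}

\paragraph{Partial regularity.} Desvillettes \cite{D15} showed that the entropy dissipation controls a weighted Fisher information. Golse, Gualdani, Imbert and Vasseur \cite{GGIV} combined an estimate of this type with truncated entropies and De Giorgi's method. For Villani's solutions in the Coulomb case, with all moments finite, they bounded by $\frac12$ the dimension of the set of singular times. The paper \cite{GIJV} localizes this approach in velocity.

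\paragraph{Fisher information and smooth solutions.} Guillen and Silvestre \cite{GS} proved that the Fisher information of classical solutions is nonincreasing, so that these solutions do not blow up. The existence of \emph{one} solution that is smooth for $t>0$ was then obtained for weighted $L^{3/2}$ data \cite{GGL}, and for data with finite entropy and a moment of order $2-\gamma$ (Ji \cite{Ji}) or $18$ (Desvillettes, Golding, Gualdani and Loher \cite{DGGL}). These works also give rates as $t\to0$.

The closest result to Theorem A is due to Xu \cite{Xu}. It is the bound \eqref{e:main} for $\gamma=-3$, on finite time intervals, as an a priori estimate for solutions assumed to be smooth and rapidly decaying. Theorem A contains this bound. Note that an a priori estimate can only be transferred to limits of smooth solutions, and an arbitrary $H$-solution is not known to be such a limit. Together with \cite{V98}, Theorem A also yields a global classical solution for every datum \eqref{e:ini}.

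\paragraph{Uniqueness.} Uniqueness holds among bounded solutions, by results of Fournier \cite{F} and Fournier and Gu\'erin \cite{FG}. Tabary \cite{T} proved uniqueness among $H$-solutions when $f_{\rm in}$ lies between two multiples of a Maxwellian and $\ln f_{\rm in}$ is of class $C^{2+\delta}$ with polynomial bounds. Corollary C requires no continuity, no lower bound and no moment beyond the energy.

\paragraph{Chain rules.} Chain rules for the total entropy appear in the gradient flow approach to \eqref{e:landau}. Carrillo, Delgadino, Desvillettes and Wu \cite{CDDW} prove one under additional weighted Lebesgue bounds. See also Duong and He \cite{DH}, who work with the cross-product form of the operator. That Gaussian convolution commutes with the collision geometry is classical; Erbar \cite{E} used it to prove a chain rule for the Boltzmann equation.

\subsection{Main steps in the proofs of Theorems A and B}

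For Theorem B we mollify $f$ with a Gaussian of width $\eps$. This commutes with the vector fields $z\times(\nabla_v-\nabla_w)$, but not with the weight $|z|^\gamma$. The resulting error is at most $(\ln\frac1\eps)^{3/4}$ times, roughly, the dissipation carried by the pairs with $\eps\lesssim|z|\lesssim\eps(\ln\frac1\eps)^{1/2}$. Among the scales $\eps=2^{-j}$ with $N\le j\le2N$, there is one for which this dissipation is $O(N^{-1}\ln N)$. Since $\frac34<1$, the error vanishes along a sequence.

Theorem B gives a local entropy inequality, by the computation of \cite[Section 3.3]{GIJV}. Theorem A then follows in three steps.

\smallskip
\noindent(a) \emph{One has $f\le2$ for $t>\tau$ and $|v|$ large.} This is a De Giorgi iteration on dyadic annuli. There, the radial diffusion is too weak to be used with two moments only. Following an idea of Xu \cite{Xu}, we recover the radial derivative from the collisions between particles of the region where $f$ is large. Lemma~\ref{l:nash} is a single-scale variant of the mixed Nash inequality of \cite{Xu}, and the weight $|v|^{3/2}$ in the iteration also appears there. Unlike \cite{Xu}, this step uses no pointwise-in-time bound on a Fisher information, so it applies before any regularity is known.

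\smallskip
\noindent(b) \emph{The times near which $f$ is bounded form a dense open set.} This uses a regularity criterion in the time variable alone, in the spirit of \cite{GGIV}.

\smallskip
\noindent(c) \emph{No interval of regularity ends before $T$.} We cut $f$ off in the region given by (a) and apply the inequality of \cite{GS} to a slightly smaller kernel. The remainder of the kernel provides a uniformly elliptic term, and hence a Riccati inequality as in \cite{Ji}. The use of intervals of regularity goes back to Leray \cite{Leray}.

\subsection{Outline of the article}

Section~\ref{s:prelim} contains bounds on the coefficients and two functional inequalities. Theorem B and the local entropy inequality are proved in Section~\ref{s:entropy}, and the two De Giorgi lemmas in Section~\ref{s:dg}. Section~\ref{s:fisher} completes the proofs of Theorem A and Corollary C. The appendix recalls why bounded solutions are classical.

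\paragraph{Notation.} We write $\jp v=(1+|v|^2)^{1/2}$, $s_+=\max(s,0)$, $\ln_+s=(\ln s)_+$ and $s\wedge s'=\min(s,s')$. The open ball of center $v$ and radius $r$ is $B_r(v)$, and $B_r=B_r(0)$. Gradients and convolutions act on velocity variables only. The Fisher information is $i(u)=\int|\nabla u|^2/u$.

\paragraph{Constants.} From now on $f$ is an $H$-solution as in Theorem A. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $\gamma,m_0,M_0,E_0,H_0,D_0$. They may change from line to line.

\section{Diffusion, dissipation and a Nash inequality}\label{s:prelim}

\subsection{The coefficients and the flux}

We have $a(z)\xi\cdot\xi'=|z|^\gamma(z\times\xi)\cdot(z\times\xi')$. If $k$ is smooth and vanishes near $0$, then
\begin{equation}\label{e:hess}
\nabla^2:\Big(\frac{k(|z|)}{|z|}\Pi(z)\Big)=-\frac{2k'(|z|)}{|z|^2}.
\end{equation}
For $a$ itself, $-\nabla^2:a$ equals $8\pi\delta_0$ if $\gamma=-3$, and $2(\gamma+3)|z|^\gamma$ otherwise. In both cases
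\begin{equation}\label{e:nu}
0\le-\nabla^2:a\le\nu+2,\qquad\text{where $\nu$ is a nonnegative measure of mass $8\pi$.}
\end{equation}
Set $A:=a*f$, $b:=(\nabla\cdot a)*f$, $\bar c:=-(\nabla^2:a)*f$ and $U:=|\cdot|^{\gamma+2}*f$.

The bounds on mass, energy and entropy imply, as usual, that $\int f\ln_+f(t)\le C$. By the entropy dissipation estimate of Desvillettes \cite{D15}, for a.e. $t$,
\begin{equation}\label{e:desv}
I(t):=1+\int\jp v^\gamma|\nabla\sqrt f|^2\dv\le C(1+D(t)).
\end{equation}
Hence $D=\frac12\cD(X)$, and the integral of $I$ over any time interval of length at most $1$ is bounded by $C$. For all $r>0$, H\"older's inequality gives $\int_{B_1(v)}f_*|z|^{-1}\dw\le M_0/r+Cr\|f\|_{L^3(B_1(v))}$. Applying Sobolev's inequality to $\jp v^{-3/2}\sqrt f$ and optimizing in $r$, we find
\begin{equation}\label{e:U}
\|\jp v^{-3}f(t)\|_{L^3}\le CI(t),\qquad U(t,v)\le C\jp v^{3/2}I(t)^{1/2}.
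\end{equation}

The weak formulation says that $\partial_tf=\nabla\cdot J$, where
\begin{equation}\label{e:J}
J:=\int ff_*\,a(z)(X-X_*)\dw=A\nabla f-bf,\qquad |J|^2\le Uf\int|\mathbf F|^2\dw .
\end{equation}
The integration by parts in $w$ is legitimate since $\int\jp w^{\gamma+2}|\nabla f|\le C(I\int\jp w^{\gamma+4}f)^{1/2}<\infty$. By \eqref{e:U} and interpolation, $\|Uf\|_{L^{5/4}(B_R)}\le C_RI^{1/2}I^{3/10}$. Therefore
\begin{equation}\label{e:Jint}
Uf\in L^{5/4}_{\rm loc}((0,T)\times\R^3),\qquad J\in L^{10/9}_{\rm loc}((0,T)\times\R^3).
\end{equation}

\subsection{Diffusion produced by the bulk}

The next lemma is a form of the usual ellipticity bound for $A$.

\begin{lemma}[Coercivity]\label{l:bulk}
There are constants $R_0\ge1$ and $K_0\ge2$ such that, for a.e. $t$, the set $G:=\{w\in B_{R_0}:f(t,w)\le K_0\}$ satisfies
\begin{equation}\label{e:bulk}
\int_Gf_*\,|z\times\xi|^2\dw\ge c\,(|\xi|^2+|v\times\xi|^2)\qquad\text{for all }v,\xi\in\R^3 .
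\end{equation}
Consequently, if a vector field $V$ vanishes on $G$, then
\begin{equation}\label{e:coer}
\cD(V)\ge c\int\jp v^\gamma f\,(|V|^2+|v\times V|^2)\dv .
\end{equation}
\end{lemma}

\begin{proof}
By the energy and entropy bounds, we can choose $R_0$ and $K_0$ so that $\int_Gf\ge m_0/2$. Let $\xi\neq0$. The points of $G$ within distance $\delta$ of the line $v+\R\xi$ carry a mass at most $2\pi R_0\delta^2K_0$. Fix $\delta$ so that this equals $m_0/4$. At the other points of $G$ we have $|z\times\xi|\ge\delta|\xi|$, and so $|v\times\xi|\le(1+R_0/\delta)|z\times\xi|$. This proves \eqref{e:bulk}. For \eqref{e:coer}, restrict $\cD(V)$ to $w\in G$ and use $|z|^\gamma\ge(|v|+R_0)^\gamma$.
\end{proof}

\subsection{A Nash inequality with a missing direction}

In the following inequality, the derivative of $f$ in the direction $e$ enters only through the dissipation.

\begin{lemma}[Mixed Nash inequality]\label{l:nash}
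Let $\kappa,s>0$, $v_0\in\R^3$, $|e|=1$ and $\mathcal B:=B_{2s}(v_0)$. Assume that $\sqrt f\in H^1(\mathcal B)$. With $g:=f\un_{f>\kappa}$ and $Y:=Y^\kappa$, set
\[
m:=\int_{\mathcal B}g,\qquad \Theta:=m+s^2\int_{\mathcal B}g\,|e\times Y|^2,\qquad \Delta:=\iint_{\mathcal B\times\mathcal B}gg_*\,|z|^\gamma|z\times(Y-Y_*)|^2 .
\]
Then, with an absolute constant $C$,
\[
\int_{B_s(v_0)}(f-\kappa)_+^{5/4}\dv\le C\Big(s^{-3/4}m^{3/4}\Theta^{1/2}+s^{-(6+\gamma)/8}m^{5/8}\Theta^{3/8}\Delta^{1/8}\Big).
\]
\end{lemma}

\begin{proof}
Replacing $f$ by $f(v_0+s\,\cdot)$ multiplies the left-hand side, $m$ and $\Theta$ by $s^{-3}$, and $\Delta$ by $s^{-6-\gamma}$. We may thus assume that $s=1$, $v_0=0$ and $e=e_1$. Let $\chi\in C_c^\infty(B_2)$ with $\un_{B_1}\le\chi\le1$, and set
\[
\phi:=\chi(f-\kappa)_+,\qquad n:=\int\phi,\qquad p:=(m\Theta)^{1/2}.
\]
We may assume $n>0$. Note that $n\le m\le p$ and $gY=\nabla(f-\kappa)_+$. By Cauchy--Schwarz,
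\[
\int_{\mathcal B}g(|Y_2|+|Y_3|)+\|\partial_2\phi\|_{L^1}+\|\partial_3\phi\|_{L^1}\le Cp .
\]
The marginal of $\phi$ in the second variable is bounded by $\|\partial_2\phi\|_{L^1}$. So a slab $\{|v_2-w_2|\le cn/p\}$ carries at most half of the mass of $\phi$, and
\begin{equation}\label{e:slab}
\int|z_2|\chi_*g_*\dw\ge\int|z_2|\phi_*\dw\ge c\,n^2/p\qquad\text{for all }v.
\end{equation}

Let $q$ be the third component of $z\times(Y-Y_*)$, so that
\[
z_2Y_1=z_2Y_{1*}+z_1(Y_2-Y_{2*})-q .
\]
For $v\in\mathcal B$, multiply this by $\operatorname{sgn}(z_2)\chi_*g_*$ and integrate in $w$. The first term on the right gives $\int|z_2|\chi_*\partial_{w_1}(f_*-\kappa)_+\dw$, which is $O(m)$ after an integration by parts in $w_1$. With \eqref{e:slab}, we obtain
\[
\frac{n^2}p|Y_1(v)|\le C\Big(p+m|Y_2(v)|+\int_{\mathcal B}g_*|q|\dw\Big).
\]
Now multiply by $g(v)$ and integrate over $\mathcal B$. Since $\iint_{\mathcal B\times\mathcal B}gg_*|q|\le Cm\Delta^{1/2}$ and $\|\partial_1\phi\|_{L^1}\le Cm+\int_{\mathcal B}g|Y_1|$,
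\[
n^2\|\partial_1\phi\|_{L^1}\le Cmp\,(p+\Delta^{1/2}).
\]
By Cauchy--Schwarz and Gagliardo's inequality $\int\phi^{3/2}\le\prod_k\|\partial_k\phi\|_{L^1}^{1/2}$,
\[
\Big(\int\phi^{5/4}\Big)^4\le n^2\Big(\int\phi^{3/2}\Big)^2\le Cmp^3(p+\Delta^{1/2}),
\]
which is the claim.
\end{proof}

We shall also use the following elementary inequalities, valid for $0<\kappa<\kappa'$:
\begin{equation}\label{e:elem}
(\sqrt f-\sqrt\kappa)_+^2\le h^\kappa(f)\le fL^\kappa,\qquad (f-\kappa)_+\le fL^\kappa,\qquad f\un_{f>\kappa'}\le\Big(\frac{2\kappa'}{\kappa'-\kappa}\Big)^2(\sqrt f-\sqrt\kappa)_+^2 .
\end{equation}

\section{$H$-solutions: local entropy identity and estimates}\label{s:entropy}

\subsection{Gaussian regularization}\label{ss:gauss}

This subsection does not use the equation. We fix $\kappa>0$, a bounded interval $\cT$, and a function $u\ge0$ on $\cT\times\R^3$ that vanishes for $v$ outside a fixed ball. We write $X^u:=\nabla u/u$ and assume that
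\begin{equation}\label{e:hypu}
u\in L^\infty_tL^1_v,\qquad\nabla\sqrt u\in L^2(\cT\times\R^3),\qquad d:=|z|^\gamma uu_*\,|z\times(X^u-X^u_*)|^2\in L^1(\cT\times\R^6).
\end{equation}
Here and in Section~\ref{ss:B}, constants may depend on everything except the small parameter $\eps>0$ and the weight $\omega$ of Lemma~\ref{l:weight}.

Let $\rho_\eps$ be the centered Gaussian density on $\R^3$ with covariance $\eps^2\mathrm{Id}$, and let $\Gamma_\eps:=\rho_\eps\otimes\rho_\eps$. Define
\[
u_\eps:=\rho_\eps*u,\qquad L_\eps:=\ln_+(u_\eps/\kappa),\qquad Y_\eps:=\nabla L_\eps,\qquad P_\eps:=\rho_\eps*Y_\eps,\qquad Y^u:=\un_{u>\kappa}X^u,
\]
and
\[
\Lambda:=30\sqrt{\ln(1/\eps)},\qquad\ell:=\Lambda\eps,\qquad\text{so that}\quad\int_{|y|>\ell/3}(1+|y|^2)\Gamma_\eps(y)\dd y\le C\eps^{10}.
\]
Since $|\nabla\rho_\eps|\le(\Lambda/\eps)\rho_\eps+C$, and by Jensen's inequality,
\begin{equation}\label{e:Yeps}
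|Y_\eps|\le C\Lambda/\eps,\qquad\int u|P_\eps|^2\le\int u_\eps|Y_\eps|^2\le i(u_\eps)\le i(u).
\end{equation}
Moreover $u_\eps\to u$ and $\nabla u_\eps\to\nabla u$ in $L^1$, and $\nabla u=0$ a.e. on $\{u=\kappa\}$. Hence $Y_\eps$, and then $P_\eps$, converge to $Y^u$ in $L^1(\cT\times\R^3)$.

On $\R^6$ we consider
\[
F:=uu_*,\qquad F_\eps:=\Gamma_\eps*F=u_\eps u_{\eps*},\qquad Z_\eps:=z\times(Y_\eps-Y_{\eps*}),\qquad\Psi_\eps:=z\times(P_\eps-P_{\eps*}).
\]

\begin{lemma}[Pointwise bounds]\label{l:point}
For a.e. $t$,
\begin{align}
|\Psi_\eps|^2&\le C\big(1\wedge\tfrac{|z|}\eps\big)^4\;\Gamma_\eps*|Z_\eps|^2,\label{e:p1}\\
F_\eps|Z_\eps|^2&\le\Gamma_\eps*(|z|^{-\gamma}d)+\kappa|z|^2\big(u_\eps|Y_\eps|^2+u_{\eps*}|Y_{\eps*}|^2\big).\label{e:p2}
\end{align}
\end{lemma}

\begin{proof}
Let $\mathcal R:=z\times(\nabla_v-\nabla_w)$. Its $k$-th component is the derivative along the linear field $(v,w)\mapsto(e_k\times z,-e_k\times z)$, whose matrix is antisymmetric. It generates rotations of $\R^6$, and so commutes with convolution by the radial function $\Gamma_\eps$. Applying this to $L_\eps+L_{\eps*}$ and to $F$ gives
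\[
\Psi_\eps=\Gamma_\eps*Z_\eps,\qquad\mathcal RF_\eps=\Gamma_\eps*\mathcal RF .
\]

For $|z|\ge\eps$, \eqref{e:p1} is Jensen's inequality. Let $|z|<\eps$, and write $y=(v,w)=y_0+\eps e$ with $y_0=(\frac{v+w}2,\frac{v+w}2)$, so that $|e|\le|z|/\eps<1$. The function $\Psi_\eps$ is invariant under the exchange of $v$ and $w$, and vanishes at $y_0$. Therefore
\[
\Psi_\eps(y)=\tfrac12\Psi_\eps(y_0+\eps e)+\tfrac12\Psi_\eps(y_0-\eps e)-\Psi_\eps(y_0)=\int_{\R^6}k(x)Z_\eps(x)\dd x,
\]
where, with $x=y_0+\eps n$,
\[
k(x)=\Gamma_\eps(x-y_0)\big(e^{-|e|^2/2}\cosh(n\cdot e)-1\big).
\]
We have $|k(x)|\le C|e|^2\exp(|n|)\Gamma_\eps(x-y_0)$ and $\Gamma_\eps(x-y)\ge c\exp(-|n|)\Gamma_\eps(x-y_0)$. Thus $\int k(x)^2\Gamma_\eps(x-y)^{-1}\dd x\le C|e|^4$, and \eqref{e:p1} follows from Cauchy--Schwarz.

We turn to \eqref{e:p2}. If $u_\eps>\kappa$ and $u_{\eps*}>\kappa$, then $Z_\eps=\mathcal RF_\eps/F_\eps$, and by Cauchy--Schwarz
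\[
F_\eps|Z_\eps|^2=\frac{|\Gamma_\eps*\mathcal RF|^2}{\Gamma_\eps*F}\le\Gamma_\eps*\frac{|\mathcal RF|^2}F=\Gamma_\eps*(|z|^{-\gamma}d).
\]
If $u_{\eps*}\le\kappa$, then $Y_{\eps*}=0$, so that $F_\eps|Z_\eps|^2\le\kappa|z|^2u_\eps|Y_\eps|^2$. The case $u_\eps\le\kappa$ is symmetric.
\end{proof}

\begin{lemma}[Weighted bound]\label{l:weight}
Let $\omega:[0,\infty)\to[0,\eps^{-3}]$ be piecewise continuous and supported in $[0,1]$, and set $\omega^\sharp(s):=\sup_{|s'-s|\le\ell}\omega(s')$. Then
\[
\int_{\cT\times\R^6}\omega(|z|)\,F\;\Gamma_\eps*|Z_\eps|^2\le\int_{\cT\times\R^6}\omega^\sharp(|z|)|z|^{-\gamma}d+C\int_{\R^3}\omega^\sharp(|z|)|z|^2\dd z+C\eps .
\]
\end{lemma}

\begin{proof}
Let $\omega^\flat(s):=\sup_{|s'-s|\le\ell/2}\omega(s')$. A displacement of length at most $\ell/3$ in $\R^6$ changes $|z|$ by less than $\ell/2$. Since $|Z_\eps|\le C|z|\eps^{-2}$, the part of $\Gamma_\eps$ outside the ball of radius $\ell/3$ contributes at most $C\eps^{-3-4+10}$ to the left-hand side. By Fubini's theorem, the other part contributes at most $\int\omega^\flat(|z|)F_\eps|Z_\eps|^2$.

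Now insert \eqref{e:p2}. For its first term, use $\Gamma_\eps*\omega^\flat(|z|)\le\omega^\sharp(|z|)+C\eps^7$ and the boundedness of $|z|$ on the support of $d$. For its second term, use \eqref{e:Yeps} and $\omega^\flat\le\omega^\sharp$.
\end{proof}

\begin{prop}[Convergence along good scales]\label{p:good}
There is a sequence $\eps\to0$ along which $P_\eps\to Y^u$ a.e. and, for every bounded measurable function $\Phi(t,v,w)$,
\[
\iiint_{|z|\le1}\Phi\,uu_*\,a(z)(X^u-X^u_*)\cdot(P_\eps-P_{\eps*})\to\iiint_{|z|\le1}\Phi\,uu_*\,a(z)(X^u-X^u_*)\cdot(Y^u-Y^u_*).
\]
The limit integral converges absolutely.
\end{prop}

\begin{proof}
The integrand on the left is the scalar product of $|z|^{\gamma/2}\sqrt F\,\Psi_\eps$ with a fixed vector field of length at most $\|\Phi\|_\infty\sqrt d$. We split the integral at $|z|=2\ell$.

\paragraph{Close pairs.} Set
\[
\vartheta(\eps):=\iiint_{|z|\le3\ell}\big(1\wedge\tfrac{|z|}\eps\big)\,d .
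\]
Since $-3\le\gamma<-2$, we have
\[
|z|^{\gamma/2}\big(1\wedge\tfrac{|z|}\eps\big)^2\le\eps^{\gamma/2}\big(1\wedge\tfrac{|z|}\eps\big)^{1/2},\qquad\text{and}\qquad\big(\tfrac{|z|}\eps\big)^{-\gamma}\le(3\Lambda)^3\big(1\wedge\tfrac{|z|}\eps\big)\quad\text{for }|z|\le3\ell .
\]
We use \eqref{e:p1}, Cauchy--Schwarz, and Lemma~\ref{l:weight} with $\omega=\eps^\gamma\un_{[0,2\ell]}$. As $\eps^\gamma\ell^5\le C\eps$, this gives
\begin{equation}\label{e:close}
\iiint_{|z|\le2\ell}\sqrt d\,|z|^{\gamma/2}\sqrt F\,|\Psi_\eps|\le C\vartheta(\eps)^{1/2}\big(\Lambda^3\vartheta(\eps)+\eps\big)^{1/2}.
\end{equation}
For $\eps=2^{-j}$ with $N\le j\le2N$, we have $\Lambda\le C\sqrt N$. For each $z\ne0$,
\[
\sum_{j=N}^{2N}(1\wedge2^j|z|)\,\un_{2^j|z|\le3C\sqrt N}\le C'\ln N,
\]
because the terms with $2^j|z|<1$ add up to at most $2$, and there are $O(\ln N)$ other nonzero terms. Integrating against $d$, we find $j_N\in[N,2N]$ such that $\vartheta(2^{-j_N})\le CN^{-1}\ln N$. Along $\eps=2^{-j_N}$, we get $\Lambda^{3/2}\vartheta(\eps)\le CN^{-1/4}\ln N$, so \eqref{e:close} tends to $0$. We pass to a subsequence along which $P_\eps\to Y^u$ a.e.

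\paragraph{Separated pairs.} For $\omega(s)=s^\gamma\un_{[2\ell,1]}(s)$ we have $\omega^\sharp(s)\le8s^\gamma\un_{s\le2}$. By \eqref{e:p1} and Lemma~\ref{l:weight}, the functions $\un_{2\ell\le|z|\le1}|z|^{\gamma/2}\sqrt F\,\Psi_\eps$ are bounded in $L^2(\cT\times\R^6)$. They converge a.e. to $\un_{|z|\le1}|z|^{\gamma/2}\sqrt F\,z\times(Y^u-Y^u_*)$. Hence the limit is in $L^2$ and the convergence is weak in $L^2$. This concludes the proof.
\end{proof}

\subsection{The local entropy identity}\label{ss:B}

\begin{proof}[Proof of Theorem B]
Let $\supp\varphi\subset\cT\times B_R$, with $\cT$ a compact subinterval of $(0,T)$. Take $\eta\in C_c^\infty(\R^3)$ with $\un_{B_{R+1}}\le\eta\le1$, and set $\chi:=\eta^2$ and $u:=\chi f$. Then \eqref{e:hypu} holds, by \eqref{e:desv}, \eqref{e:Jint} and the bound
\[
d\le3|\mathbf F|^2+12|z|^{\gamma+2}ff_*\big(|\nabla\eta|^2+|\nabla\eta|_*^2\big).
\]

\paragraph{The regularized identity.} Testing $\partial_tf=\nabla\cdot J$ with $v\mapsto\chi(v)\rho_\eps(x-v)$ shows that $u_\eps$ is absolutely continuous in $t$, with $\partial_tu_\eps\in L^1_tL^\infty_v$. The ordinary chain rule gives
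\begin{equation}\label{e:regid}
\iint h^\kappa(u_\eps)\,\partial_t\varphi=\iint J\cdot\nabla\big(\chi\,\rho_\eps*(\varphi L_\eps)\big)=\iint J\cdot\varphi P_\eps+\iint J\cdot W_\eps,
\end{equation}
where
\[
W_\eps:=\chi\big[\rho_\eps*(\varphi Y_\eps)-\varphi\,\rho_\eps*Y_\eps\big]+\chi\,\rho_\eps*(L_\eps\nabla\varphi)+\big(\rho_\eps*(\varphi L_\eps)\big)\nabla\chi .
\]
Since $u\in L^\infty_tL^1_v\cap L^1_tL^3_v\subset L^{5/3}$, the left-hand side of \eqref{e:regid} tends to that of \eqref{e:chain}.

\paragraph{Lower order terms.} All norms here are on $\cT\times\R^3$. By \eqref{e:Yeps}, $Y_\eps$ is bounded in $L^2$, and the $L^{10}$ norm of the bracket in $W_\eps$ is at most
\[
C\eps\|Y_\eps\|_{L^{10}}\le C\eps(\Lambda/\eps)^{4/5}\to0 .
\]
Also $L_\eps\to\ln_+(u/\kappa)$ in $L^{10}$, because $|\ln_+(s/\kappa)-\ln_+(s'/\kappa)|^{10}\le C|s-s'|$. As $\chi=1$ near the support of $\varphi$, we obtain $W_\eps\to L^\kappa\nabla\varphi$ in $L^{10}$. By \eqref{e:Jint},
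\[
\iint J\cdot W_\eps\to\iint J\cdot L^\kappa\nabla\varphi=\tfrac12\int\cD(X,L^\kappa\nabla\varphi)\dt .
\]
The last integral converges absolutely because $Uf(L^\kappa)^2$ is locally integrable.

\paragraph{The main term.} Put $\Xi:=ff_*a(z)(X-X_*)$. Symmetrizing on $\{|z|\le1\}$,
\[
\iint J\cdot\varphi P_\eps=\iiint_{|z|>1}\Xi\cdot\varphi P_\eps+\tfrac14\iiint_{|z|\le1}(\varphi-\varphi_*)\,\Xi\cdot(P_\eps+P_{\eps*})+\tfrac14\iiint_{|z|\le1}(\varphi+\varphi_*)\,\Xi\cdot(P_\eps-P_{\eps*}).
\]
In the last two integrals only $v,w\in B_{R+1}$ contribute, and there $f=u$. Let $\eps\to0$ along the sequence of Proposition~\ref{p:good}. That proposition handles the third integral.

Each of the first two integrals is the pairing of $\mathbf F$ with an a.e. convergent sequence. Its squared $L^2$ norm is at most $C\iint u|P_\eps|^2\le C$, because $|z|^{\gamma+2}\un_{|z|>1}$ and $|z|^{\gamma+2}(\varphi-\varphi_*)^2$ are bounded. So this sequence converges weakly in $L^2$.

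Thus all three integrals converge to the absolutely convergent integrals obtained by replacing $P_\eps$ with $Y^\kappa$. Their sum is $\frac12\int\cD(X,\varphi Y^\kappa)\dt$, and \eqref{e:chain} follows.
\end{proof}

\subsection{Local entropy estimates}

The computation below is adapted from \cite[Section 3.3]{GIJV}. We keep the whole dissipation, which will be needed at large velocities.

\begin{lemma}[Local entropy estimate]\label{l:lee}
Let $\kappa\ge1$, let $\zeta\in C_c^\infty(\R^3)$ with $0\le\zeta\le1$, and let $0<t'<t''<t^*<T$. Then
\begin{multline*}
\esssup_{t''<t<t^*}\int\zeta^2h^\kappa(f)\dv+\int_{t''}^{t^*}\cD(\zeta Y^\kappa)\dt\\
\le C\int_{t'}^{t^*}\!\!\int_{\supp\zeta}\Big(\kappa+\frac1{t''-t'}+\|\nabla\zeta\|_\infty^2U\Big)f\big(L^\kappa+(L^\kappa)^2\big)\dv\dt .
\end{multline*}
\end{lemma}

\begin{proof}
Write $L=L^\kappa$, $Y=Y^\kappa$, $f^+=(f-\kappa)_+$, $\delta=1/\|\nabla\zeta\|_\infty$ and $W=\zeta(\zeta Y+2L\nabla\zeta)$. By Theorem B, $\frac{\mathrm d}{\mathrm dt}\int\zeta^2h^\kappa(f)=-\frac12\cD(X,W)$ in the sense of distributions. We shall prove that, for a.e. $t$,
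\begin{equation}\label{e:fixedt}
-\tfrac12\cD(X,W)\le-\tfrac14\cD(\zeta Y)+C\int_{\supp\zeta}(\kappa+\delta^{-2}U)f(L+L^2)\dv .
\end{equation}
The lemma then follows upon multiplying by $1\wedge\frac{(t-t')_+}{t''-t'}$, integrating in time, and using \eqref{e:elem}.

\paragraph{Truncation of the kernel.} Let $\theta$ be smooth and nondecreasing, equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. For $0<\sigma<\frac12$, put $\tilde a(z):=\theta(|z|/\sigma)(1-\theta(\sigma|z|))a(z)$. Uniformly in $\sigma$,
\[
|\nabla^j\tilde a|\le C|z|^{\gamma+2-j}\quad(j=0,1,2),\qquad\int_{B_1}|\nabla^2:\tilde a|\le8\pi,
\]
the last bound coming from \eqref{e:hess}. By dominated convergence and Fatou's lemma, it suffices to prove \eqref{e:fixedt} with $\tilde a$ in place of $a$ in $\cD$. We denote this form by $\tilde\cD$. All the integrals below converge absolutely.

Since $W$ vanishes where $f\le\kappa$, and $f_*(X_*-Y_*)=\nabla(f\wedge\kappa)_*$,
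\[
-\tfrac12\tilde\cD(X,W)=-\iint ff_*\,\tilde a\,(Y-Y_*)\cdot W+\int\tilde b\cdot fW=:N_1+N_2,\qquad\tilde b:=(\nabla\cdot\tilde a)*(f\wedge\kappa).
\]

\paragraph{The term $N_2$.} We have $fW=\zeta^2\nabla f^++2\zeta fL\nabla\zeta$. Integrating by parts,
\[
N_2\le C\int_{\supp\zeta}\big(|\nabla\cdot\tilde b|+\delta^{-1}|\tilde b|\big)fL .
\]
Splitting the convolutions at $|z|=1$ gives $|\tilde b|+|\nabla\cdot\tilde b|\le C\kappa$, which suffices if $\delta\ge1$. If $\delta<1$, splitting at $|z|=\delta$ gives $|\tilde b|\le C(\kappa\delta+U/\delta)$. In both cases $N_2$ is bounded by the last term in \eqref{e:fixedt}.

\paragraph{The term $N_1$.} Let $V:=\zeta Y-\zeta_*Y_*$, so that $\zeta(Y-Y_*)=V-(\zeta-\zeta_*)Y_*$. Expanding and symmetrizing,
\begin{align*}
N_1={}&-\tfrac12\tilde\cD(\zeta Y)-2\iint ff_*L\,\tilde aV\cdot\nabla\zeta\\
&+\tfrac12\iint(\zeta-\zeta_*)^2\,\tilde a\,(\nabla f^+)_*\cdot\nabla f^++2\iint(\zeta-\zeta_*)fL\,\tilde a\,(\nabla f^+)_*\cdot\nabla\zeta .
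\end{align*}
The second term is at most $\frac14\tilde\cD(\zeta Y)+4\delta^{-2}\int_{\supp\zeta}UfL^2$. We integrate by parts in $v$ and $w$ in the third term, and in $w$ in the fourth. The resulting kernels satisfy
\[
\big|\partial_{v_i}\partial_{w_j}\big((\zeta-\zeta_*)^2\tilde a_{ij}\big)\big|\le C\delta^{-2}|z|^{\gamma+2},\qquad\big|\partial_{w_j}\big((\zeta-\zeta_*)\tilde a_{ij}\big)\big|\le C\delta^{-1}|z|^{\gamma+2},
\]
and the first one vanishes unless $v$ or $w$ lies in $\supp\zeta$. So these two terms are at most $C\delta^{-2}\int_{\supp\zeta}UfL$. This proves \eqref{e:fixedt}.
\end{proof}

\section{De Giorgi lemmas}\label{s:dg}

We fix $\tau\in(0,1\wedge T)$. From now on, constants may also depend on $\tau$. We use the following standard fact: if $e_j\ge0$ and $e_{j+1}\le C^{j+1}(e_j^p+e_j^q)$ with $p,q>1$, then $e_j\to0$ provided that $e_0$ is below a positive threshold depending only on $C,p,q$.

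\subsection{Large velocities}

\begin{prop}[Bound on the tail]\label{p:tail}
There is a constant $R_1$ such that $f\le2$ a.e. in $(\tau,T)\times\{|v|>R_1\}$.
\end{prop}

\begin{proof}
Let $t^*\in(\tau,T)$ and $R\ge\max(16,2R_0)$. For $j\ge0$, define
\[
\kappa_j:=2-2^{-j},\qquad t_j:=t^*-\tfrac\tau2(1+2^{-j}),\qquad\Omega_j:=\big\{(1-2^{-j-1})R<|v|<(2+2^{-j-1})R\big\}.
\]
Take $\zeta_j\in C_c^\infty(\Omega_{2j})$ with $\un_{\Omega_{2j+1}}\le\zeta_j\le1$ and $|\nabla\zeta_j|\le C4^j/R$. Set $L_j:=L^{\kappa_j}$, $\cD_j(t):=\cD(\zeta_jY^{\kappa_j})$ and
\[
\cE_j:=\esssup_{t_{j+1}<t<t^*}\int\zeta_j^2h^{\kappa_j}(f)\dv+\int_{t_{j+1}}^{t^*}\cD_j\dt .
\]
By \eqref{e:U}, $R^{-2}U\le CI(t)^{1/2}$ on $\Omega_0$. Lemma~\ref{l:lee} and Cauchy--Schwarz in time give
\begin{equation}\label{e:Ej}
\cE_j\le C\,16^j\,\big\|f(L_j+L_j^2)\big\|_{L^2(t_j,t^*;L^1(\Omega_{2j}))}.
\end{equation}

\paragraph{Initial smallness.} We have $f(L_0+L_0^2)\le Cf^{21/20}$. By H\"older's inequality, the energy bound and \eqref{e:U},
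\[
\int_{\Omega_0}f^{21/20}\le\Big(\int_{\Omega_0}f\Big)^{39/40}\|f\|_{L^3(\Omega_0)}^{3/40}\le CR^{-39/20}(R^3I)^{3/40}.
\]
Hence
\begin{equation}\label{e:E0}
R^{3/2}\cE_0\le CR^{-9/40}.
\end{equation}

\paragraph{Nonlinearization.} Let $\kappa':=\frac12(\kappa_j+\kappa_{j+1})$ and $s:=4^{-j}R^{(\gamma+2)/2}$. Cover $\Omega_{2j+2}$ by balls $B_s(v_k)$ centered in $\Omega_{2j+2}$, in such a way that the balls $B_{2s}(v_k)$ have bounded overlap. The latter lie in $\Omega_{2j+1}$, since $2s\le2^{-2j-3}R$. On each of them we apply Lemma~\ref{l:nash} at level $\kappa'$ with $e=v_k/|v_k|$. Call $m_k,\Theta_k,\Delta_k$ the corresponding quantities. We claim that, for a.e. $t\in(t_{j+1},t^*)$,
\begin{equation}\label{e:sums}
\sum_km_k\le C4^j\cE_j,\qquad\sum_k\Delta_k\le C\cD_j,\qquad\sum_k(\Theta_k-m_k)\le C\cD_j .
\end{equation}
The first bound follows from \eqref{e:elem}. The second holds because $\zeta_jY^{\kappa_j}=Y^{\kappa'}$ on $\Omega_{2j+1}\cap\{f>\kappa'\}$. For the third, note that for $v\in B_{2s}(v_k)$ and $\xi\in\R^3$,
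\[
s^2|e\times\xi|^2\le CR^\gamma|v_k\times\xi|^2\le C\jp v^\gamma(|\xi|^2+|v\times\xi|^2),
\]
and apply \eqref{e:coer} to $\zeta_jY^{\kappa_j}$, which vanishes on $B_{R_0}$.

For $\gamma\in[-3,-2)$ we have $|\gamma+2|\le1$ and $|\gamma+2|(6+\gamma)\le3$. Thus $s^{-3/4}\le4^jR^{3/8}$ and $s^{-(6+\gamma)/8}\le4^jR^{3/16}$. In each term of Lemma~\ref{l:nash} the exponents of $m,\Theta,\Delta$ add up to more than $1$, so we may sum over $k$ by H\"older's inequality. With \eqref{e:sums},
\[
\int_{\Omega_{2j+2}}(f-\kappa')_+^{5/4}\dv\le C^{j+1}\big(R^{3/8}\cE_j^{3/4}+R^{3/16}\cE_j^{5/8}\big)\big(\cE_j+\cD_j(t)\big)^{1/2}.
\]

\paragraph{Convergence.} We have $f(L_{j+1}+L_{j+1}^2)\le Cf^{5/4}\un_{f>\kappa_{j+1}}\le C^{j+1}(f-\kappa')_+^{5/4}$. Taking the $L^2$ norm in time and using \eqref{e:Ej}, we find that $e_j:=R^{3/2}\cE_j$ satisfies
\[
e_{j+1}\le C^{j+1}\big(e_j^{5/4}+e_j^{9/8}\big),
\]
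with $C$ independent of $R$ and $t^*$. By \eqref{e:E0}, there is a constant $R_1$ such that $e_j\to0$ whenever $R\ge R_1$. As $h^\kappa$ is nonincreasing in $\kappa$, this implies that $f\le2$ a.e. for $t^*-\frac\tau2<t<t^*$ and $R<|v|<2R$. Since $t^*$ and $R\ge R_1$ are arbitrary, the proof is complete.
\end{proof}

\subsection{Bounded velocities}

Put $n(t):=\|f(t)\|_{L^3(B_{R_1})}$. By \eqref{e:U}, this function is locally integrable.

\begin{lemma}[Regularity criterion]\label{l:core}
There is a constant $\eta>0$ with the following property. If $K\ge K_0$ and $\tau+\frac1K<t^*<T$, then
\[
\int_{t^*-1/K}^{t^*}n(t)\dt\le\eta K^{-5/6}\quad\implies\quad f\le2K\ \text{ a.e. in }\big(t^*-\tfrac1{2K},t^*\big)\times\R^3 .
\]
\end{lemma}

\begin{proof}
Let $\kappa_j:=K(2-2^{-j})$, $t_j:=t^*-\frac1{2K}(1+2^{-j})$, $L_j:=L^{\kappa_j}$ and $g_j:=(\sqrt f-\sqrt{\kappa_j})_+$. Set
\[
\cE_j:=\esssup_{t_{j+1}<t<t^*}\int g_j^2\dv+\int_{t_{j+1}}^{t^*}\!\!\int|\nabla g_j|^2\dv\dt .
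\]
By Proposition~\ref{p:tail}, $g_j$, $L_j$ and $Y^{\kappa_j}$ vanish outside $B_{R_1}$. Since $\kappa_j\ge K_0$, \eqref{e:coer} gives $\cD(Y^{\kappa_j})\ge c\int|\nabla g_j|^2$. Apply Lemma~\ref{l:lee} with $\zeta=1$ on $B_{R_1}$, and let $\|\nabla\zeta\|_\infty\to0$. The term containing $U$ disappears, since $Uf(L_j+L_j^2)$ is locally integrable by \eqref{e:Jint}. With \eqref{e:elem}, we obtain
\[
\cE_j\le C2^jK\int_{t_j}^{t^*}\!\!\int f(L_j+L_j^2)\le C2^jK^{1/3}\int_{t_j}^{t^*}\!\!\int f^{5/3}\un_{f>\kappa_j}.
\]
For $j=0$, the bound $\int_{B_{R_1}}f^{5/3}\le M_0^{2/3}n$ yields $K^{1/2}\cE_0\le C\eta$. Next, $f\un_{f>\kappa_{j+1}}\le C4^jg_j^2$ by \eqref{e:elem}, while $\int g_j^{10/3}\le C\|g_j\|_{L^2}^{4/3}\|\nabla g_j\|_{L^2}^2$. Therefore
\[
K^{1/2}\cE_{j+1}\le C^{j+1}\big(K^{1/2}\cE_j\big)^{5/3}.
\]
If $\eta$ is small enough, then $\cE_j\to0$, which proves the lemma.
\end{proof}

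\section{Fisher information and full regularity}\label{s:fisher}

\subsection{A localized Fisher information estimate}

The derivative of the Fisher information at a smooth positive function $u$ is
\[
\langle i'(u),g\rangle=-\int\big(2\Delta\ln u+|\nabla\ln u|^2\big)g\dv .
\]
For a kernel $a_1(z)=\alpha(|z|)|z|^2\Pi(z)$, the collision operator is $Q_1(u,u)$, where
\[
Q_1(u,g):=(a_1*u):\nabla^2g-\big((\nabla^2:a_1)*u\big)g .
\]
We use \cite[Theorem 1.1]{GS} in the differential form in which it is proved there; see also \cite[Section 2]{Ji}.

\begin{thm}[Guillen--Silvestre]\label{t:GS}
Assume that $\alpha>0$ and $r|\alpha'(r)|\le\sqrt{19}\,\alpha(r)$ for all $r>0$. If $u$ is smooth, positive, and equal to a Gaussian outside a ball, then $\langle i'(u),Q_1(u,u)\rangle\le0$.
\end{thm}

\begin{prop}[Estimate on an interval of regularity]\label{p:fisher}
Let $(s_0,s_1)\subset(2\tau,T)$, and assume that $f$ is locally bounded in $(s_0,s_1)\times\R^3$. Then
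\[
n(t)\le C\Big(1+\frac1{t-s_0}\Big)\qquad\text{for }s_0<t<s_1,
\]
where $C$ depends neither on $s_0,s_1$ nor on the local bounds of $f$.
\end{prop}

\begin{proof}
By Proposition~\ref{p:smooth}, $f$ is a classical solution on $(s_0,s_1)\times\R^3$. By Propositions~\ref{p:tail} and~\ref{p:smooth},
\begin{equation}\label{e:wall}
f+|\nabla f|+|\nabla^2f|+|A|\le C\qquad\text{for }2\tau<t<T,\quad R_1+2\le|v|\le R_1+5 .
\end{equation}

\paragraph{Splitting the kernel.} Write $a=a_1+a_2$ with $a_2(z):=\frac14\jp z^\gamma|z|^2\Pi(z)$. The matrix $a_2$ is smooth, and bounded together with all its derivatives. The kernel $a_1$ corresponds to $\alpha(r)=r^\gamma-\frac14\jp r^\gamma$. Since $\alpha\ge\frac34r^\gamma$ and $|\alpha'|\le3r^{\gamma-1}$, we have $r|\alpha'|\le4\alpha$. So Theorem~\ref{t:GS} applies to $a_1$.

By \eqref{e:bulk}, there is a constant $\lambda>0$ such that $a_2*f\ge2\lambda\,\mathrm{Id}$ on $B_{R_1+4}$. Let $\mu:=\sigma e^{-|v|^2}$, with $\sigma>0$ so small that $a_1*\mu\le\lambda\,\mathrm{Id}$. Take $\chi\in C_c^\infty(B_{R_1+3})$ with $\un_{B_{R_1+2}}\le\chi\le1$, and set
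\[
g:=\chi f,\qquad u:=g+\mu .
\]
The matrix
\[
A-a_1*u=a_2*f+a_1*\big((1-\chi)f\big)-a_1*\mu
\]
is at least $\lambda\,\mathrm{Id}$ on $B_{R_1+4}$. By \eqref{e:wall} and the mass bound, its $C^2(B_{R_1+4})$ norm is at most $C$. Gluing it to $\lambda\,\mathrm{Id}$ with a cutoff, we get a symmetric matrix field $\mathsf B\ge\lambda\,\mathrm{Id}$ with $\|\mathsf B(t)\|_{C^2(\R^3)}\le C$, such that $A=a_1*u+\mathsf B$ on $B_{R_1+3}$.

\paragraph{The equation for $u$.} From $\partial_tf=A:\nabla^2f-(\nabla^2:A)f$ we deduce that
\[
\partial_tu=Q_1(u,u)+\nabla\cdot(\mathsf B\nabla u)+\Sigma,
\]
where
\[
\Sigma:=-Q_1(u,\mu)-\nabla\cdot(\mathsf B\nabla\mu)-(\nabla\cdot\mathsf B)\cdot\nabla g-(\nabla^2:\mathsf B)g-2A\nabla\chi\cdot\nabla f-fA:\nabla^2\chi .
\]
The last two terms are bounded by \eqref{e:wall}, and are supported in $B_{R_1+3}$, where $u\ge\mu\ge c$. By \eqref{e:nu} and the bound $|a_1*u|\le C(1+\|u\|_{L^2})$,
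\[
|Q_1(u,\mu)|\le C\jp v^2\mu\,\big(1+\|u\|_{L^2}+\nu*u\big).
\]
Moreover $\|u\|_{L^2}^2\le\|u\|_{L^1}^{1/2}\|u\|_{L^3}^{3/2}\le Ci(u)^{3/2}$. Using $u\ge\mu$, $u\ge g$ and $\nabla g=\nabla u-\nabla\mu$, we conclude that
\begin{equation}\label{e:Sigma}
\int\frac{\Sigma^2}u\dv\le C\big(1+i(u)^{3/2}\big).
\end{equation}

\paragraph{The Riccati inequality.} Let $\psi:=\ln u$ and $\cK:=\int u|\nabla^2\psi|^2$. Since $u=\mu$ outside a ball, all the integrations by parts below are justified. The identities
\[
i(u)=-\int u\Delta\psi,\qquad\int u|\nabla\psi|^4=-\int u\big(|\nabla\psi|^2\Delta\psi+2\nabla^2\psi\nabla\psi\cdot\nabla\psi\big)
\]
give $i(u)^2\le C\cK$ and $\int u|\nabla\psi|^4\le C\cK$. In particular, $|\langle i'(u),\Sigma\rangle|\le C\cK^{1/2}(\int\Sigma^2/u)^{1/2}$. Next, summing over repeated indices,
\[
\langle i'(u),\nabla\cdot(\mathsf B\nabla u)\rangle=-2\int u\,\mathsf B_{ij}\,\partial_{ik}\psi\,\partial_{jk}\psi-2\int u\,\partial_k\mathsf B_{ij}\,\partial_{ik}\psi\,\partial_j\psi\le-2\lambda\cK+C\cK^{1/2}i(u)^{1/2}.
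\]
Together with Theorem~\ref{t:GS} and \eqref{e:Sigma}, this yields
\[
\frac{\mathrm d}{\mathrm dt}i(u)\le-\lambda\cK+C\big(1+i(u)^{3/2}\big)\le-c\,i(u)^2+C\qquad\text{on }(s_0,s_1).
\]
Hence $i(u(t))\le C(1+(t-s_0)^{-1})$. Finally $n\le\|u\|_{L^3}\le Ci(u)$, by Sobolev's inequality.
\end{proof}

\subsection{The singular set is empty}

\begin{proof}[Proof of Theorem A]
We may assume that $4\tau<T$. Let $\mathcal O$ be the open set of those $t\in(2\tau,T)$ such that $f\in L^\infty((t-r,t+r)\times\R^3)$ for some $r>0$. We claim that, for $t\in(2\tau,T)$,
\begin{equation}\label{e:crit}
\limsup_{r\to0^+}\frac1r\int_{t-r}^tn(s)\dd s<\infty\quad\implies\quad t\in\mathcal O .
\end{equation}
Indeed, fix $K\ge\max(K_0,1/\tau)$ so large that $\int_{t-1/K}^tn\le\frac\eta2K^{-5/6}$. Then choose $t^*\in(t,t+\frac1{2K})$, with $t^*<T$, so close to $t$ that $\int_t^{t^*}n\le\frac\eta2K^{-5/6}$. Lemma~\ref{l:core} bounds $f$ on the time interval $(t^*-\frac1{2K},t^*)$, which contains $t$.

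By \eqref{e:crit}, $\mathcal O$ contains the Lebesgue points of $n$ in $(2\tau,T)$, so it is dense in that interval. Let $(s_0,s_1)$ be a connected component of $\mathcal O$. By Proposition~\ref{p:fisher}, $n$ is bounded to the left of $s_1$. If $s_1<T$, then \eqref{e:crit} gives $s_1\in\mathcal O$, which is absurd. Thus every component ends at $T$, and by density $\mathcal O=(2\tau,T)$.

Proposition~\ref{p:fisher} now gives $n\le C$ on $(3\tau,T)$. Fix $K\ge\max(K_0,1/\tau)$ with $C/K\le\eta K^{-5/6}$. Applying Lemma~\ref{l:core} with every $t^*\in(4\tau,T)$, we get $f\le2K$ on $(4\tau,T)\times\R^3$. Since $\tau$ is arbitrarily small, this is \eqref{e:main}. The regularity of $f$ follows from Proposition~\ref{p:smooth}.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Corollary C]
We use the following result, proved in \cite{F} for $\gamma=-3$ and in \cite{FG} for $\gamma>-3$. On a bounded time interval, \eqref{e:landau} has at most one weak solution with a given datum that has bounded mass and energy and belongs to $L^1_tL^\infty_v$. Bounded $H$-solutions are weak solutions, by \eqref{e:J}. So the first assertion follows from Theorem A. For the second, existence is proved in \cite{V98}. By Theorem A, it remains to show that an $H$-solution with bounded datum is bounded near $t=0$.

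Let $\kappa(t)$ solve $\kappa'=(8\pi+2M_0)\kappa^2$ with $\kappa(0)=1+\|f_{\rm in}\|_\infty$, on a small interval $[0,t_1]$. Set $g:=(f-\kappa(t))_+$. Since $f$ is classical for $t>0$, Kato's inequality gives
\[
\partial_tg\le\nabla\cdot(A\nabla g-bg)+\un_{f>\kappa}(\bar c\,\kappa-\kappa').
\]
By \eqref{e:nu}, $\bar c\le8\pi\kappa+2M_0+\nu*g$, so the last term is at most $\kappa\,\nu*g$. By Theorem A, $A$ and $b$ are bounded on $[s,t_1]\times\R^3$ for each $s>0$. Testing with cutoffs that tend to $1$, and using Gronwall's lemma, we obtain
\begin{equation}\label{e:gron}
\int g(t)\dv\le e^{8\pi\kappa(t_1)t_1}\int g(s)\dv\le e^{8\pi\kappa(t_1)t_1}\|f(s)-f_{\rm in}\|_{L^1},\qquad0<s<t\le t_1 .
\end{equation}

Let $H(f):=\int f\ln f$, and let $s\to0$ along times at which condition 1 of Definition~\ref{d:H} holds. Then $f(s)\rightharpoonup f_{\rm in}$ weakly in $L^1$, by the Dunford--Pettis theorem. By Pinsker's inequality,
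\[
c\|f(s)-f_{\rm in}\|_{L^1}^2\le H(f(s))+H(f_{\rm in})-2H\big(\tfrac{f(s)+f_{\rm in}}2\big)\le2H(f_{\rm in})-2H\big(\tfrac{f(s)+f_{\rm in}}2\big).
\]
The entropy is weakly lower semicontinuous on sets of bounded mass and energy, so $f(s)\to f_{\rm in}$ in $L^1$. Now \eqref{e:gron} shows that $f\le\kappa(t_1)$ on $(0,t_1]\times\R^3$.
\end{proof}

\appendix

\section{Appendix: bounded solutions are classical}

Statements of this kind are well known; see \cite[Appendix A.1]{GIJV} and \cite{BP}. We give the argument in order to record the dependence of the constants, and the regularity in time of the nonlocal coefficients.

\begin{prop}\label{p:smooth}
Let $0<t_1<t_2\le T$, and assume that $f\le K$ a.e. in $(t_1,t_2)\times B_2(v_0)$. Then all the derivatives $\partial_v^\beta f$ and $\partial_t\partial_v^\beta f$ are continuous in $(t_1,t_2)\times B_1(v_0)$. For $r>0$, $\partial_v^\beta f$ is bounded in $(t_1+r,t_2)\times B_1(v_0)$ by a constant depending only on $\beta,K,r$, an upper bound for $|v_0|$, and $\gamma,m_0,M_0,E_0,H_0,D_0$.
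\end{prop}

\begin{proof}
Each step below holds on a slightly smaller cylinder than the previous one. The coefficients $A$ and $b$ are bounded, since $a$ and $\nabla a$ are integrable near $0$ and bounded away from $0$. The matrix $A$ is uniformly elliptic by \eqref{e:bulk}. Also $\nabla f=2\sqrt f\,\nabla\sqrt f$ is locally in $L^2$. Thus $f$ is a bounded energy solution of $\partial_tf=\nabla\cdot(A\nabla f-bf)$, and it is H\"older continuous by the De Giorgi--Nash theorem \cite[Chapter VI]{Lieb}.

Let $\chi(v)$ be a cutoff supported in the current ball and equal to $1$ near a smaller one. Split $A$ and $b$ according to $f=\chi f+(1-\chi)f$. The contributions of $\chi f$ have as many H\"older continuous $v$-derivatives as $\chi f$. On the smaller ball, any $v$-derivative of the contributions of $(1-\chi)f$ has the form $\int\phi(w)f(t,w)\dw$, with $\phi$ smooth and bounded, and $|\nabla\phi|\le C\jp w^{-1}$. By \eqref{e:J} and \eqref{e:U},
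\[
\Big|\frac{\mathrm d}{\mathrm dt}\int\phi f\dw\Big|\le C\int\frac{|J|}{\jp w}\dw\le CD^{1/2}\Big(\int\frac{Uf}{\jp w^2}\dw\Big)^{1/2}\le C(1+D)^{3/4}.
\]
(The test function $\phi$ is a limit of compactly supported ones satisfying the same bounds.) So these contributions are smooth in $v$, with all their $v$-derivatives of class $C^{1/4}$ in $t$.

Consequently, if the $v$-derivatives of $f$ up to order $k$ are H\"older continuous, then so are those of $A$ and $bf$. The interior Schauder estimates for equations in divergence form \cite[Chapter IV]{Lieb}, applied to the equation differentiated $k$ times, show that the derivatives of order $k+1$ are H\"older continuous. By induction this holds at every order, with bounds depending only on the quantities listed. The continuity of $\partial_t\partial_v^\beta f$ is then read from the equation.
\end{proof}

\end{document}
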